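\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\usepackage[headings]{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{principle}[theorem]{Guiding Principle}

\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\RR}{\mathbf R}
\newcommand{\CC}{\mathbf C}
\newcommand{\FF}{\mathbf F}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\cO}{\mathscr O}
\newcommand{\cK}{\mathcal K}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Fr}{\mathrm{Fr}}
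\DeclareMathOperator{\gr}{gr}

\title[Moduli of stable curves in characteristic $p$]{Moduli of stable curves in characteristic $p$:\\ Hodge--de Rham degeneration {\it \&} torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every genus $g\geq 1$ and every prime $p$, the Hodge--de Rham spectral sequence of $\Mbar_{g,n}$ in characteristic $p$ fails to degenerate once $n$ is large, and the integral de Rham cohomology acquires $p$-torsion. In genus one, for $p\geq 5$, the spectral sequence degenerates if and only if $n\leq 2p$. We also prove that the singular cohomology of $\Mbar_{1,n}$ is torsion free away from $2$ and $3$ for all $n$, so that in genus one the de Rham torsion has no topological explanation.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper compares the Hodge, de Rham, and singular cohomology of the stack $\Mbar_{g,n}$ of stable pointed curves, with integral and mod $p$ coefficients. We address two questions.

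\smallskip
\noindent
{\bf I. Degeneration.} Does the Hodge--de Rham spectral sequence of $\Mbar_{g,n}$ degenerate in characteristic $p$? We show that this holds for all $n$ only in genus $0$, and we find the exact range of degeneration in genus $1$.

\smallskip
\noindent
{\bf II. Torsion.} Is the cohomology of $\Mbar_{g,n}$ torsion free, away from the primes dividing the orders of its stabilizers? For de Rham cohomology the answer is no in every positive genus. For singular cohomology in genus $1$ the answer is yes.

\smallskip
The negative answers come from a single construction. In characteristic $p$, high tensor powers of the de Rham bundle of the universal curve contain Frobenius pullbacks. Modular forms give sections of these, and logarithmic geometry turns the sections into cohomology classes on the compactified moduli space.

\subsection{The moduli space over the integers}
The stack $\Mbar_{g,n}$ is smooth and proper over $\ZZ$. Over any field $k$ it has a spectral sequence
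\[
E_1^{j,i}=H^i(\Mbar_{g,n}/k,\Omega^j)\Longrightarrow H^{i+j}_{\dR}(\Mbar_{g,n}/k).
\]
Throughout, \textbf{degeneration} means degeneration at $E_1$. It holds in characteristic $0$. For tame stacks that lift modulo $p^2$, it holds in characteristic $p$ when the dimension is less than $p$~\cite{DI,Sat}.

In genus $0$ there is no restriction on $p$. Keel's presentation of $\Mbar_{0,n}$ as an iterated blowup~\cite{Keel} shows that its spectral sequence always degenerates and that its Hodge, de Rham, and singular cohomology are torsion free. For any fixed $g$, the stacks $\Mbar_{g,n}$ are tame outside a finite set of primes that does not depend on $n$. One may therefore hope that they behave like $\Mbar_{0,n}$ at the remaining primes. To our knowledge, this has not been decided in any positive genus.

\subsection{Every positive genus}
Our first result shows that there is no prime at which this hope is realized.

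\begin{maintheorem}\label{thmA}
Let $g\geq 1$ and let $p$ be any prime. For all sufficiently large $n$:
\begin{enumerate}
\item the Hodge--de Rham spectral sequence of $\Mbar_{g,n}$ over $\FF_p$ does not degenerate, and
\item $H^\ast_{\dR}(\Mbar_{g,n}/\ZZ)$ contains an element of order $p$.
\end{enumerate}
\end{maintheorem}

\subsection{The threshold in genus one}
For $g\geq 2$ we do not make the bound on $n$ explicit. In genus $1$ we determine the bound in (1) at every tame prime.

\begin{maintheorem}\label{thmB}
Let $p\geq 5$ and $n\geq 1$. The following are equivalent:
\begin{enumerate}
\item $n\leq 2p$;
\item the Hodge numbers of $\Mbar_{1,n}$ over $\FF_p$ are equal to those over $\QQ$;
\item the Hodge--de Rham spectral sequence of $\Mbar_{1,n}$ over $\FF_p$ degenerates.
\end{enumerate}
\end{maintheorem}

The first failure at a tame prime is thus $\Mbar_{1,11}$ in characteristic $5$.

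\subsection{Singular {\it \&} de Rham torsion}
For a smooth proper scheme over $\ZZ_p$, torsion in the $p$-adic \'etale cohomology of the geometric generic fiber forces torsion in de Rham cohomology~\cite[Theorem~1.1]{BMS}. This is not the source of the torsion in genus $1$.

\begin{maintheorem}\label{thmC}
The singular cohomology $H^\ast(\Mbar_{1,n}(\CC),\ZZ[1/6])$ is torsion free for every $n$. On the other hand, $H^{14p-1}_{\dR}(\Mbar_{1,n}/\ZZ)$ contains an element of order $p$ whenever $p$ is prime and $n\geq 14p-1$.
\end{maintheorem}

Inverting $6$ is necessary, since $H^4(\Mbar_{1,1}(\CC),\ZZ)=\ZZ/24$. We do not claim that $14p-1$ is optimal. For $p\geq 5$ and $n\geq 14p-1$, Theorems~\ref{thmB} and~\ref{thmC} give strict inequalities of total dimensions
\[
\dim H^\ast(\Mbar_{1,n}(\CC),\FF_p)\;<\;\dim H^\ast_{\dR}(\Mbar_{1,n}/\FF_p)\;<\;\sum_{i,j}\dim H^i(\Mbar_{1,n}/\FF_p,\Omega^j).
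\]

\subsection{Previous work on degeneration and torsion}
The closest precedent for our results on degeneration is due to Petrov~\cite{Petrov}. Answering a question of Deligne and Illusie, he constructed a smooth projective variety of dimension $p+1$ that lifts to the Witt vectors and whose spectral sequence does not degenerate. His variety approximates the classifying stack of a finite flat group scheme built from a supersingular elliptic curve. Frobenius twists and supersingular curves also appear below, but we detect differentials through the Gauss--Manin connection and its $p$-curvature, relying on Katz~\cite{Katz}. For recent examples of nonzero higher differentials in characteristic $p$, see~\cite{Cheng}.

Bhatt, Morrow, and Scholze found surfaces with torsion in crystalline cohomology and none in $p$-adic \'etale cohomology, over $\ZZ_2$ and over extensions of $\ZZ_p[\zeta_p]$~\cite{BMS}; see also~\cite{LL}. Theorem~\ref{thmC} exhibits the same discrepancy on moduli spaces of curves.

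The rational cohomology of $\Mbar_{1,n}$ is well understood through work of Getzler~\cite{Getzler}, Consani--Faber~\cite{CF}, and Petersen~\cite{Petersen}. These results, like Scholl's on Kuga--Sato varieties~\cite{Scholl}, use the semisimplicity of representations of $S_n$ or $\mathrm{SL}_2$, which fails at the primes that concern us. Taelman showed that the stack of smooth genus $1$ curves has $p$-torsion in its singular cohomology for every $p$~\cite{Taelman}, in contrast with Theorem~\ref{thmC}. The birational geometry of $\Mbar_{1,n}$ in characteristic $p$ was studied by Sawin~\cite{Sawin}.

\subsection{User's guide}
Section~\ref{sec:symbols} attaches a \emph{symbol} to a cohomology class on $\Mbar_{g,n}$. The existence of classes with given symbol is Corollary~\ref{cor:cuspidal}, and the two tests that we apply to symbols are Propositions~\ref{prop:test-deg} and~\ref{prop:test-tors}. Theorem~\ref{thmA} and the second half of Theorem~\ref{thmC} are proved in Section~\ref{sec:all-genus}, and Theorem~\ref{thmB} in Section~\ref{sec:threshold}. Section~\ref{sec:singular} proves the first half of Theorem~\ref{thmC}. It depends only on Section~\ref{sec:weighted}.

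\section{Preliminaries}

Sheaves on Deligne--Mumford stacks are taken on the \'etale site.

\subsection{The de Rham bundle}\label{sec:bundle}
Fix $g\geq 1$. Let $S=\Mbar_{g,1}$, let $\partial$ be its boundary divisor, and let $S^\circ=S\smallsetminus\partial$. Let $\pi\colon C\to S$ be the universal curve, with marking $x_0$. We give $S$ and $C$ the logarithmic structures defined by $\partial$ and $\pi^{-1}\partial$; the marking does not contribute. The morphism $\pi$ is logarithmically smooth, and its sheaf of relative logarithmic differentials is $\omega_\pi$.

The sheaf $H=R^1\pi_\ast[\cO_C\to\omega_\pi]$ is a vector bundle of rank $2g$. It carries the logarithmic Gauss--Manin connection $\nabla$, a horizontal perfect alternating pairing, and the Hodge filtration $H=F^0\supset F^1=\EE$, where $\EE=\pi_\ast\omega_\pi$. Put $\lambda=\det\EE$. The \textbf{Higgs field} $\theta=\gr\nabla$ is given by the Kodaira--Spencer map $\EE\to\EE^\vee\otimes\Omega^1_S(\log\partial)$. This map is nonzero in every characteristic, and it is an isomorphism when $g=1$.

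Now work over $\FF_p$, and let $G=\mathrm{GL}_{2g}$. A representation $M$ of $G$ determines a vector bundle $M(H)$ with a connection. To filter it, choose locally a complement to $\EE$ in $H$, let $\mathbf G_m$ act with weight $1$ on $\EE$ and weight $0$ on the complement, and let $F^jM(H)$ be the sum of the weight spaces of weight at least $j$. Maps of representations give horizontal filtered maps, and $\gr M(H)=M(\gr H)$. The Higgs field and the $p$-curvature of $M(H)$ are obtained from those of $H$ through the action of the Lie algebra of $G$. The image in $\gr^j$ of a section of $F^j$ is called its \textbf{leading term}.

Let $\Fr$ denote absolute Frobenius. The Frobenius twist $M^{(1)}$ gives the bundle $M^{(1)}(H)=\Fr^\ast M(H)$. Its sections of the form $\Fr^\ast s$ are horizontal, its Higgs field is zero, and its Hodge degrees are those of $M(H)$ multiplied by $p$.

\begin{proposition}\label{prop:katz}
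Over $S^\circ$, the $p$-curvature $\psi$ of $H$ is nonzero and takes values in nilpotent endomorphisms. If $g=1$, then at a supersingular point $\psi$ is a nonzero endomorphism whose kernel and image are both $\EE$.
\end{proposition}

\begin{proof}
Let $H'\subset H$ be the conjugate subbundle. By~\cite[Theorem~3.2]{Katz}, the $p$-curvature factors through a map $H/H'\to H'\otimes\Fr^\ast\Omega^1_{S^\circ}$, which is up to sign the Frobenius pullback of the Kodaira--Spencer map. When $g=1$, the projection $H'\to H/\EE$ is the Hasse invariant, so $H'=\EE$ at supersingular points.
\end{proof}

\subsection{Weighted curves {\it \&} cyclic orderings}\label{sec:weighted}
In this subsection $g=1$. For a weight vector $A\in(0,1]^n$, Hassett's stack $\Mbar_{1,A}$ is smooth and proper over $\ZZ$~\cite{Hassett}. It maps to $S$ by forgetting all markings but the first. If the weights increase across a single wall $\sum_{i\in I}A_i=1$, the stack is replaced by its blowup along the locus where the markings in $I$ coincide; see~\cite[Section~4]{Hassett} and~\cite{BM}. That locus is a Hassett stack with fewer markings.

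Write $\cK_d$ for the Hassett stack with markings $x_0,\dots,x_d$ of total weight at most $1$. Any $A$ can be made generic by decreasing it slightly, without changing $\Mbar_{1,A}$. Scaling $A$ then crosses the walls one at a time, and we obtain the following.

\begin{lemma}\label{lem:blowups}
Every $\Mbar_{1,A}$ with $d+1$ markings, in particular $\Mbar_{1,d+1}$, is obtained from $\cK_d$ by a sequence of blowups over $S$. Each center is a Hassett stack of genus $1$ with fewer markings. \qed
\end{lemma}

The stack $\cK_d$ maps to the $d$-fold fiber power $P$ of $C\to S$, and this is an isomorphism over $S^\circ$. Over the cusp, it is the modification that puts the markings in cyclic order on the tropical circle. Modular descriptions of toric and logarithmic modifications by orderings appear in work of Losev--Manin~\cite{LM} and of Ranganathan, Santos-Parker, and Wise~\cite{RSW}. We need a periodic version.

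Let $w_1,\dots,w_d$ be coordinates on $\RR^d$ and put $w_0=0$. The hyperplanes $w_i-w_j\in\ZZ$ cut $\RR^d$ into unimodular simplices. Let $Z_d$ be the smooth toric scheme whose fan is the cone over this triangulation. Its torus has coordinates $z_1,\dots,z_d,q$, and $\ZZ^d$ acts by multiplying the $z_i$ by powers of $q$. By the \textbf{Tate disc} we mean the base of the Tate curve, either formal over a field or analytic over $\CC$.

\begin{proposition}\label{prop:toric}
Over the Tate disc, $\cK_d=Z_d/\ZZ^d$. The map $\cK_d\to P$ is the toric modification that refines the tiling of $\RR^d$ by unit cubes to the above triangulation.
\end{proposition}

\begin{proof}
The projection $Z_{d+1}\to Z_d$ maps each cone onto a cone, and identifies at most one pair of its rays. It is therefore a family of nodal curves. The fibers over $q=0$ are infinite chains of rational curves. With $z_0=1$, the equations $z_{d+1}=q^az_i$ for $a\in\ZZ$ and $0\leq i\leq d$ define sections in the smooth locus, and each component of a chain meets one of them. Dividing by $z_{d+1}\mapsto qz_{d+1}$ gives a family of weighted stable curves. We obtain a proper morphism $Z_d/\ZZ^d\to\cK_d$ over the disc, which is an isomorphism for $q\neq 0$.

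A point of $\cK_d$ over $q=0$ is an oriented cycle of rational curves, each carrying a marking. It is specified by a cyclically ordered partition of $\{0,\dots,d\}$, together with the ratios of the markings lying on each component. Modulo $\ZZ^d$, a cell of the triangulation is specified by the cyclically ordered partition that the points $w_i\in\RR/\ZZ$ define. The coordinates on its torus orbit are exactly these ratios. So the morphism is bijective, and it is an isomorphism by Zariski's main theorem. The last assertion follows from $C=Z_1/\ZZ$.
\end{proof}

\subsection{Frobenius twists inside tensor powers}
Let $V$ be the standard representation of $G=\mathrm{GL}_{2g}$ over $\FF_p$, and let $\rho=(2g-1,\dots,1,0)$. The Steinberg module $\St$ is the simple module of highest weight $(p-1)\rho$. It is polynomial of degree
\[
c=(p-1)g(2g-1).
\]
From now on, $M$ denotes $\St\otimes\St$. The next lemma is a standard consequence of the theory of tilting modules; compare~\cite{Donkin}.

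\begin{lemma}\label{lem:steinberg}
The representation $M$ has the following properties.
\begin{enumerate}
\item For all $m\geq0$, the module $M\otimes(V^{\otimes m})^{(1)}$ is a direct summand of $V^{\otimes(2c+pm)}$.
\item It contains $(\det V)^{\otimes(p-1)(2g-1)}$ as a submodule.
\item Over any extension field, every nonzero nilpotent element of $\mathfrak{gl}_{2g}$ acts nontrivially on it.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\mu=(p-1)\rho+(p,0,\dots,0)$. The induced module $H^0(\mu)$ is $\St\otimes V^{(1)}$ by~\cite[II.3.19]{Jantzen}, and this is simple by Steinberg's tensor product theorem. So it is also the Weyl module of highest weight $\mu$. The highest weight of $\St\otimes V^{\otimes p}$ is $\mu$, with multiplicity one. The universal properties of Weyl and induced modules give maps
\[
\St\otimes V^{(1)}\to\St\otimes V^{\otimes p}\to\St\otimes V^{(1)}
\]
that are bijective in weight $\mu$. The composite is then an isomorphism. By induction, $\St\otimes(V^{\otimes m})^{(1)}$ is a summand of $\St\otimes V^{\otimes pm}$.

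The indecomposable tilting module whose highest weight is a $p$-regular partition of $c$ is a summand of $V^{\otimes c}$~\cite[Section~4]{Erdmann}. This applies to $\St$, which is tilting, because $(p-1)\rho$ has distinct parts. We obtain (1).

Comparing highest weights gives $\St\cong\St^\vee\otimes(\det V)^{\otimes(p-1)(2g-1)}$, which implies (2).

For (3), work over an algebraically closed field. The kernel of the action is closed and stable under conjugation. If it contained a nonzero nilpotent element, it would contain a negative simple root vector $f_\alpha$. Let $v$ be a highest weight vector of $\St$. Then $e_\alpha f_\alpha v=(p-1)v\neq0$, so $f_\alpha(v\otimes v)=f_\alpha v\otimes v+v\otimes f_\alpha v\neq0$.
\end{proof}

\subsection{Inclusion of subsets}\label{sec:subsets}
Consider a plane with basis $e,f$. Its $k$-th tensor power has a basis indexed by subsets of $\{1,\dots,k\}$, which record the positions of $f$. Let $W_i$ be the span of the subsets of size $i$, viewed as a space of functions on those subsets. The nilpotent endomorphisms $e\mapsto f$ and $f\mapsto e$ act by the Leibniz rule as the operators $U\colon W_i\to W_{i+1}$ and $D\colon W_i\to W_{i-1}$ given by
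\[
(Uv)(J)=\sum_{I\subset J}v(I),\qquad (Dv)(J)=\sum_{I\supset J}v(I).
\]
Part (1) below is a special case of Wilson's computation of the ranks of inclusion matrices~\cite{Wilson}.

\begin{lemma}\label{lem:subsets}
Let $k$ be even.
\begin{enumerate}
\item Over $\QQ$, and over $\FF_p$ if $k\leq 2p-2$, the map $U\colon W_i\to W_{i+1}$ is injective for $i<k/2$ and surjective for $i\geq k/2$.
\item Over $\FF_p$ with $k=2p$, there is $u\in W_p$ with $Uu=0$ and $Du\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $i<k/2$ and $Uv=0$. Fix a subset $I_0$ of size $i$ and a subset $Z\supset I_0$ of size $2i+1$. For $J\subset Z$ with $|J|>i$, summing $Uv$ over the subsets of $J$ gives $(|J|-i)\sum_{I\subset J}v(I)=0$. The factor lies between $1$ and $k/2$, so it is invertible. By inclusion--exclusion,
\[
v(I_0)=\sum_{T\subset I_0}(-1)^{|T|}\sum_{I\subset Z\smallsetminus T}v(I)=0.
\]
Surjectivity follows by transposing and passing to complements.

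For (2), let $u$ be the indicator function of the subsets of size $p$ that contain $1$. The values of $Uu$ are $0$ and $p$. If $1\notin J$, then $(Du)(J)=1$.
\end{proof}

\section{Symbols of cohomology classes}\label{sec:symbols}

Fix $g\geq 1$ and $d\geq 1$. Put $X=\Mbar_{g,d+1}$, with markings $x_0,\dots,x_d$, and let $\pi\colon P\to S$ be the $d$-fold fiber power of $C$. Remembering only $x_0$ and $x_i$ gives a map $X\to\Mbar_{g,2}=C$, and these maps define $\nu\colon X\to P$. A superscript $\circ$ denotes restriction to $S^\circ$. Both $X^\circ$ and $P^\circ$ are smooth and proper over $S^\circ$, and $\nu$ is birational on each fiber.

\subsection{The intuition {\it \&} strategy}
By the K\"unneth formula, $H^{\otimes d}$ is a summand of the relative de Rham cohomology of $P$ in degree $d$. A de Rham class on $X$ therefore determines a horizontal section of $H^{\otimes d}$, and a class in Hodge cohomology determines a section of $\gr H^{\otimes d}$ killed by $\theta$. If the spectral sequence degenerates, every section that arises in the second way is the leading term of a horizontal section.

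\begin{principle}
The equation $\theta u=0$ is linear over all functions, while $\nabla s=0$ is linear only over $p$-th powers. If the kernel of $\theta$ contains a sufficiently positive bundle, it has too many sections for all of them to be leading terms of horizontal sections.
\end{principle}

In characteristic $0$, Hodge theory prevents the kernel of $\theta$ from containing positive subbundles. In characteristic $p$, Lemma~\ref{lem:steinberg} supplies them. We first explain how to pass between sections and cohomology classes.

\subsection{Classes on the fiber power}
Work over $\FF_p$. Give $P$ the product logarithmic structure, and write $\Omega_P^\bullet$ and $\Omega^\bullet_{P/S}$ for its absolute and relative \emph{logarithmic} de Rham complexes. Let $\mathscr I$ be either $\cO_S$ or $\cO_S(-\partial)$.

\begin{proposition}\label{prop:edge}
Every horizontal global section of $\mathscr I\otimes H^{\otimes d}$ is the image of a class in $H^d(P,\mathscr I\Omega_P^\bullet)$. Every global section of $\mathscr I\otimes\gr^jH^{\otimes d}$ killed by $\theta$ is the image of a class in $H^{d-j}(P,\mathscr I\Omega^j_P)$.
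\end{proposition}

\begin{proof}
Filtering by forms from the base gives a spectral sequence
\[
E_1^{a,b}=\mathscr I\otimes\Omega^a_S(\log\partial)\otimes R^b\pi_\ast\Omega^\bullet_{P/S}\Longrightarrow R^{a+b}\pi_\ast(\mathscr I\Omega^\bullet_P)
\]
whose first differential is $\nabla$~\cite{KO}. Let $e_i\colon P\to P$ replace the $i$-th coordinate by $x_0$. Since $x_0$ lies in the smooth locus of $C\to S$, the $e_i$ are morphisms of logarithmic stacks over $S$. They are commuting idempotents. Hence $\epsilon=\prod_i(1-e_i^\ast)$ is a projector, acting compatibly on this spectral sequence and on the Leray spectral sequence of $\pi$.

On the relative cohomology of the $i$-th factor, $e_i^\ast$ is the projection to degree $0$. By the K\"unneth formula, $\epsilon R^b\pi_\ast\Omega^\bullet_{P/S}$ vanishes for $b<d$ and equals $H^{\otimes d}$ for $b=d$. It follows that $\epsilon R^b\pi_\ast(\mathscr I\Omega_P^\bullet)$ vanishes for $b<d$, and for $b=d$ it is the kernel of $\nabla$ on $\mathscr I\otimes H^{\otimes d}$. The Leray spectral sequence now identifies $\epsilon H^d(P,\mathscr I\Omega^\bullet_P)$ with the global sections of this kernel.

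For the second assertion, repeat the argument for the complex $\bigoplus_j\mathscr I\Omega_P^j[-j]$ with zero differential. The first differential of the spectral sequence is then $\theta$.
\end{proof}

\subsection{The symbol}
Work over $R=\ZZ$ or $R=\FF_p$. Over $S^\circ$, the top relative de Rham cohomology of $X$ and of $P$ is identified with $\cO$ by the trace map $\int$. The traces are horizontal, and they are compatible with $\nu^\ast$ because $\nu$ has degree one. The cup product pairing on $H^{\otimes d}$ is perfect.

\begin{definition}
The \textbf{symbol} of $\beta\in H^d_{\dR}(X/R)$ is the section $\sigma(\beta)$ of $H^{\otimes d}$ over $S^\circ$ such that
\[
\int_{P^\circ/S^\circ}\sigma(\beta)\cup h=\int_{X^\circ/S^\circ}\beta\cup\nu^\ast h
\]
for all local sections $h$ of $H^{\otimes d}$. The same formula in Hodge cohomology defines the symbol of $\alpha\in H^{d-j}(X,\Omega^j)$, a section $\sigma(\alpha)$ of $\gr^jH^{\otimes d}$ over $S^\circ$.
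\end{definition}

Symbols commute with reduction modulo $p$. If a class agrees on $X^\circ$ with the pullback of a class on $P^\circ$ whose image in relative cohomology is a section $s$ of $H^{\otimes d}$ or $\gr H^{\otimes d}$, then its symbol is $s$.

\begin{lemma}\label{lem:symbol}
The section $\sigma(\beta)$ is horizontal. If $\beta$ and $\alpha$ are the images of the same class in $H^d(X,\Omega^{\geq j})$, then $\sigma(\beta)$ lies in $F^j$ and has leading term $\sigma(\alpha)$.
\end{lemma}

\begin{proof}
The image of $\beta$ in relative cohomology is horizontal. Cup product, pullback, and trace all respect the Gauss--Manin connection, so $\sigma(\beta)$ is horizontal. For the second claim, note that relative forms of degree greater than $d$ vanish. Thus $\beta\cup\nu^\ast h=0$ for $h\in F^{d-j+1}$, and the annihilator of $F^{d-j+1}$ is $F^j$. For $h\in F^{d-j}$ the product is computed in $\Omega^d_{X^\circ/S^\circ}$, and so it is the product of $\alpha$ with the pullback of the leading term of $h$.
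\end{proof}

\begin{corollary}\label{cor:cuspidal}
Over $\FF_p$, every horizontal section of $H^{\otimes d}(-\partial)$ on $S$ is the symbol of a class in $H^d_{\dR}(X/\FF_p)$. Every section of $\gr^jH^{\otimes d}(-\partial)$ on $S$ killed by $\theta$ is the symbol of a class in $H^{d-j}(X,\Omega^j)$.
\end{corollary}

\begin{proof}
The reduced preimage $Y\subset X$ of $\partial$ is a union of boundary divisors, so it has normal crossings. The logarithmic structure of $P$ is trivial on $P^\circ$, so $\nu$ is a logarithmic morphism from $(X,Y)$ to $P$. For $\mathscr I=\cO_S(-\partial)$, pullback therefore carries $\mathscr I\Omega^\bullet_P$ into $\Omega^\bullet_X(\log Y)(-Y)$. This is a subcomplex of the ordinary de Rham complex of $X$. Now apply Proposition~\ref{prop:edge}.
\end{proof}

\subsection{Two tests}

\begin{proposition}\label{prop:test-deg}
Suppose that the Hodge--de Rham spectral sequence of $X$ over $\FF_p$ degenerates. Then the symbol of any $\alpha\in H^{d-j}(X,\Omega^j)$ is the leading term of a horizontal section of $F^jH^{\otimes d}$ over $S^\circ$.
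\end{proposition}

\begin{proof}
Degeneration implies that $\alpha$ lifts to $H^d(X,\Omega^{\geq j})$. Apply Lemma~\ref{lem:symbol}.
\end{proof}

\begin{proposition}\label{prop:test-tors}
Suppose that $\beta\in H^d_{\dR}(X/\FF_p)$ has a nonzero symbol lying in $F^j$ for some $j>d/2$. Then $H^{d+1}_{\dR}(X/\ZZ)$ contains an element of order $p$.
\end{proposition}

\begin{proof}
If not, the Bockstein sequence shows that $\beta$ lifts to $\tilde\beta\in H^d_{\dR}(X/\ZZ)$. Over $\CC$, the horizontal section $\sigma(\tilde\beta)$ is fixed by the monodromy group $\mathrm{Sp}_{2g}(\ZZ)$, which is Zariski dense in the symplectic group. The group scheme $\mathrm{Sp}(H)$ is flat over $\ZZ$, so it fixes $\sigma(\tilde\beta)$ over all of $S^\circ$. Reducing modulo $p$, it fixes $\sigma(\beta)$.

At a geometric point, let $\mathbf G_m\subset\mathrm{Sp}(H)$ act with weight $1$ on $\EE$ and weight $-1$ on a Lagrangian complement. Its weights on $F^jH^{\otimes d}$ are at least $2j-d>0$. Hence $\sigma(\beta)=0$, a contradiction.
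\end{proof}

The forgetful map $\Mbar_{g,n+1}\to\Mbar_{g,n}$ has a section. So the spectral sequence and the de Rham cohomology of $\Mbar_{g,n}$ are direct summands of those of $\Mbar_{g,n+1}$, and we obtain the following.

\begin{lemma}\label{lem:retract}
For fixed $g$ and $p$, non-degeneration persists as $n$ increases. So does the presence of $p$-torsion in a given degree of de Rham cohomology. \qed
\end{lemma}

\section{Curves of arbitrary genus}\label{sec:all-genus}

We work over $\FF_p$, for an arbitrary prime $p$. Let $B=\Mbar_g$ if $g\geq 2$, and $B=\Mbar_{1,1}$ if $g=1$. The bundle $H$ and its structures are pulled back from $B$, and $\partial$ is the preimage of the boundary of $B$.

\subsection{Frobenius pullbacks of modular forms}

\begin{lemma}\label{lem:big}
For any proper closed subset of $B$, there are $k>0$ and a nonzero section $t$ of $\lambda^{\otimes k}$ on $B$ that vanishes on it.
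\end{lemma}

\begin{proof}
A power of $\lambda$ is the pullback of an ample line bundle on the minimal compactification of $\mathcal A_g$~\cite[V.2]{FC}, and the Torelli map is generically finite. So $\lambda$ is big on the coarse space of $B$, which is an irreducible projective variety. The closed subset lies in an effective Cartier divisor, and Kodaira's lemma provides $t$.
\end{proof}

Antisymmetrization embeds $\lambda$ in $\EE^{\otimes g}$. We therefore regard a section $t$ of $\lambda^{\otimes k}$ as a section of
\[
\EE^{\otimes m}=F^mH^{\otimes m}=\gr^mH^{\otimes m},\qquad m=gk.
\]
Its pullback $\Fr^\ast t$ is horizontal, is killed by $\theta$, and has Hodge degree $pm$. By Lemma~\ref{lem:steinberg}(1), we have a split inclusion of filtered bundles with connection
\begin{equation}\label{eq:summand}
M(H)\otimes\Fr^\ast H^{\otimes m}\subset H^{\otimes d},\qquad d=2c+pm.
\end{equation}

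\subsection{Torsion}

\begin{theorem}\label{thm:torsion}
Let $t$ be a nonzero section of $\lambda^{\otimes k}$, with $k>0$, that vanishes on the boundary of $B$. Put $d=2c+pgk$. Then $H^{d+1}_{\dR}(\Mbar_{g,n}/\ZZ)$ contains an element of order $p$ for all $n\geq d+1$.
\end{theorem}

\begin{proof}
The alternating pairing gives a horizontal trivialization of $\det H$, which has Hodge degree $g$. By Lemma~\ref{lem:steinberg}(2), there is thus a nowhere vanishing horizontal section $\delta$ of $F^cM(H)$. Under~\eqref{eq:summand}, the product $\delta\otimes\Fr^\ast t$ is a nonzero horizontal section of $H^{\otimes d}(-\partial)$. It is a symbol by Corollary~\ref{cor:cuspidal}. It lies in $F^{c+pm}$, and $c+pm>d/2$. Proposition~\ref{prop:test-tors} and Lemma~\ref{lem:retract} finish the proof.
\end{proof}

Together with Lemma~\ref{lem:big}, this proves Theorem~\ref{thmA}(2). When $g=1$ we take for $t$ the discriminant. Then $k=12$ and $d=2(p-1)+12p=14p-2$, which is the second assertion of Theorem~\ref{thmC}.

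\subsection{Non-degeneration}
The generic stabilizer of $B$ is trivial if $g\geq3$, and it acts on $H$ through $\pm1$ if $g\leq 2$. As $M$ has even degree, the generic stabilizer acts trivially on $M(H)$. So $M(H)$ descends, with its filtration and connection, to a vector space $\mathsf M$ over the function field $L_0$ of the coarse space of $B$. Let $L$ be the function field of a connected \'etale chart of $S^\circ$. The extension $L/L_0$ is separable, and $\mathsf M\otimes_{L_0}L=M(H)_L$.

\begin{lemma}\label{lem:lifting}
Suppose that the Hodge--de Rham spectral sequence of $\Mbar_{g,n}$ over $\FF_p$ degenerates for every $n$. Then each $u\in\gr^j\mathsf M$ with $\theta u=0$ is the leading term of a horizontal element of $F^jM(H)_L$.
\end{lemma}

\begin{proof}
Choose $t$ as in Lemma~\ref{lem:big}, vanishing on the boundary and on the poles of $u$. After replacing $t$ by a power, $u\otimes t^p$ is a regular section of $\gr^jM(H)\otimes\lambda^{\otimes pk}(-\partial)$ on $S$. Thus $u\otimes\Fr^\ast t$ is a section of $\gr^{j+pm}H^{\otimes d}(-\partial)$, and it is killed by $\theta$. By Corollary~\ref{cor:cuspidal} and Proposition~\ref{prop:test-deg}, it is the leading term of a horizontal section over $S^\circ$. Projecting to the summand~\eqref{eq:summand}, we find a horizontal element
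\[
s\in F^{j+pm}\bigl(M(H)\otimes\Fr^\ast H^{\otimes m}\bigr)_L=\sum_{i=0}^mF^{j+p(m-i)}M(H)_L\otimes\Fr^\ast(F^iH^{\otimes m})_L
\]
with leading term $u\otimes\Fr^\ast t$.

Choose a linear functional $\ell\colon H_L^{\otimes m}\to L$ with $\ell(t)=1$. Its Frobenius pullback is horizontal, so $(1\otimes\Fr^\ast\ell)(s)$ is horizontal. The map $1\otimes\Fr^\ast\ell$ sends the displayed terms with $i<m$ into $F^{j+1}$, and the term with $i=m$ into $F^j$. Hence $(1\otimes\Fr^\ast\ell)(s)$ lies in $F^j$ and has leading term $u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}(1)]
By Lemma~\ref{lem:retract}, it suffices to contradict the hypothesis of Lemma~\ref{lem:lifting}. Let $r=\dim B$, so that $[L_0:L_0^p]=p^r$. Evaluating $\theta$ on a basis of derivations of $L_0$ gives operators $\theta_1,\dots,\theta_r$. On $\gr H$, all products $\theta_i\theta_j$ vanish. The action of $\mathfrak{gl}_{2g}$ on $M$ respects brackets and $p$-th powers, so on $\gr\mathsf M$ the $\theta_i$ commute and satisfy $\theta_i^p=0$. The kernel of an operator whose $p$-th power is zero has at least $1/p$ times the dimension of the whole space. Applying this $r$ times gives
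\[
\dim_{L_0}\ker\theta\geq p^{-r}\dim M,\qquad\text{that is,}\qquad\dim_{L_0^p}\ker\theta\geq\dim M.
\]

The kernel is graded. So it contains $\dim M$ homogeneous elements that are linearly independent over $L_0^p$. By separability, they remain independent over $L^p$. Lemma~\ref{lem:lifting} lifts them to horizontal elements of $M(H)_L$. The lifts are independent over $L^p$, as one sees from the terms of lowest Hodge degree in a relation. Horizontal vectors that are independent over the field of constants $L^p$ are independent over $L$. Therefore $M(H)_L$ has a horizontal basis, and its $p$-curvature vanishes. This contradicts Proposition~\ref{prop:katz} and Lemma~\ref{lem:steinberg}(3).
\end{proof}

\section{The threshold in genus one}\label{sec:threshold}

In this section $g=1$, and the ground field is $\QQ$ or $\FF_p$ with $p\geq5$. Then $S$ is the weighted projective line $\PP(4,6)$, with $\lambda=\cO(1)$ and $\Omega^1_S(\log\partial)=\lambda^{\otimes2}$. All the stacks that appear are tame.

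\subsection{Removing logarithmic poles}
Let $Y\subset\cK_d$ be the preimage of the cusp. It has normal crossings by Proposition~\ref{prop:toric}.

\begin{lemma}\label{lem:poles}
Pullback identifies $H^i(P,\Omega^j_P)$ with $H^i(\cK_d,\Omega^j(\log Y))$. The map
\[
H^i(\cK_d,\Omega^j)\to H^i(\cK_d,\Omega^j(\log Y))
\]
is surjective for $i=j$ and bijective for $i>j$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:toric}, the map $\cK_d\to P$ is locally a toric modification. So the derived pushforward of $\cO$ is $\cO$, and $\Omega^j_P$ pulls back to $\Omega^j(\log Y)$. The first claim follows from the projection formula.

The residue filtration on $\Omega^j(\log Y)/\Omega^j$ has graded pieces indexed by $k\geq1$. Pull them back along the \'etale double cover of $\partial=B(\ZZ/2)$ by a point. The $k$-th piece becomes a sum of pushforwards of the sheaves $\Omega^{j-k}$ of orbit closures of codimension $k$ in $Z_d$. These are smooth projective toric varieties, on which $\Omega^{j-k}$ has cohomology only in degree $j-k$. Since $2$ is invertible, $\Omega^j(\log Y)/\Omega^j$ has no cohomology in degrees $i\geq j$.
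\end{proof}

\subsection{A class that does not survive}

\begin{proposition}\label{prop:failure}
The Hodge--de Rham spectral sequence of $\Mbar_{1,2p+1}$ over $\FF_p$ does not degenerate.
\end{proposition}

\begin{proof}
Take $d=2p$. Since $\gr H=\lambda\oplus\lambda^{-1}$, the bundle $\gr^pH^{\otimes2p}$ is trivial, with fiber the space $W_p$ of Section~\ref{sec:subsets}. The Higgs field acts on it by $U$. So the vector $u$ of Lemma~\ref{lem:subsets}(2) is a global section killed by $\theta$. By Proposition~\ref{prop:edge} with $\mathscr I=\cO_S$, it comes from $H^p(P,\Omega^p_P)$. By Lemma~\ref{lem:poles}, that class lifts to $H^p(\cK_{2p},\Omega^p)$. Pulling back, we obtain a class in $H^p(\Mbar_{1,2p+1},\Omega^p)$ with symbol $u$.

Suppose the spectral sequence degenerates. By Proposition~\ref{prop:test-deg}, there is a horizontal section $s$ of $F^pH^{\otimes 2p}$ over $S^\circ$ with leading term $u$. Horizontal sections are killed by the $p$-curvature. At a supersingular point $x$, choose a symplectic basis $e,f$ of $H_x$ with $e\in\EE_x$. By Proposition~\ref{prop:katz}, the $p$-curvature acts on $H_x^{\otimes2p}$ as a nonzero multiple of $D$. Thus $Ds(x)=0$. But $s(x)\in u+\bigoplus_{i<p}W_i$, so the component of $Ds(x)$ in $W_{p-1}$ is $Du\neq0$.
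\end{proof}

\subsection{Hodge numbers below the threshold}

\begin{proposition}\label{prop:hodge-K}
If $d\leq2p-1$, then $\cK_d$ has the same Hodge numbers over $\FF_p$ as over $\QQ$.
\end{proposition}

\begin{proof}
We first show that $\dim H^i(P,\Omega_P^j)$ is the same over the two fields. By the K\"unneth formula, $H^{j,i}=R^i\pi_\ast\Omega^j_{P/S}$ is a sum of copies of $\lambda^{\otimes(j-i)}$. The Higgs field
\[
\theta^{j,i}\colon H^{j,i}\to H^{j-1,i+1}\otimes\lambda^{\otimes2}
\]
is a direct sum of constant matrices $U$. Each comes from a K\"unneth summand $H^{\otimes k}$ with $k\leq d$ and $k\equiv i+j\pmod 2$. If $i+j$ is even then $k\leq2p-2$, and by Lemma~\ref{lem:subsets}(1) the rank of $\theta^{j,i}$ is the same over the two fields.

Filtering $\Omega^j_P$ by forms from the base gives an exact sequence
\[
0\to\operatorname{coker}\theta^{j,i-1}\to R^i\pi_\ast\Omega^j_P\to\ker\theta^{j,i}\to0.
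\]
One of the outer terms is a sum of copies of an odd power of $\lambda$. The automorphism $-1$ acts on it by $-1$, so it has no cohomology on $S$. The other is a sum of copies of an even power of $\lambda$, and we have just seen that the number of copies is independent of the field. The cohomology of a power of $\lambda$ on $\PP(4,6)$ lies in degrees $0$ and $1$, and its dimension is independent of the field. The claim now follows from the Leray spectral sequence, which has only two columns.

By Lemma~\ref{lem:poles}, the numbers $\dim H^i(\cK_d,\Omega^j)$ agree over the two fields for $i>j$. By Serre duality they agree for $i<j$. Finally, $\chi(\cK_d,\Omega^j)$ is constant over $\operatorname{Spec}\ZZ[1/6]$, so they agree for $i=j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Assume (1), and write $h$ for the sum of all Hodge numbers. Let $b\colon\widetilde N\to N$ be the blowup of a smooth center $Z$ of codimension $r$ in a smooth stack. In any characteristic, $b_\ast\Omega^j_{\widetilde N}=\Omega^j_N$, we have $R^ab_\ast\Omega^j_{\widetilde N}=\Omega_Z^{j-a}$ for $0<a<r$, and the remaining direct images vanish~\cite[IV.1]{Gros}. These identifications are canonical, so they apply \'etale locally to stacks. Thus
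\[
h(\widetilde N)\leq h(N)+(r-1)h(Z).
\]
Equality holds over $\QQ$, by the blowup formula for Betti numbers. Apply Lemma~\ref{lem:blowups} and Proposition~\ref{prop:hodge-K}, and induct on the number of markings. We find that $h$ over $\FF_p$ is at most $h$ over $\QQ$, for every Hassett stack of genus $1$ with at most $2p$ markings. Each Hodge number is upper semicontinuous on $\operatorname{Spec}\ZZ[1/6]$, so (2) follows.

Assume (2). By semicontinuity and degeneration in characteristic $0$,
\[
\dim H^\ast_{\dR}(\Mbar_{1,n}/\FF_p)\geq\dim H^\ast_{\dR}(\Mbar_{1,n}/\QQ)=h(\Mbar_{1,n}/\QQ)=h(\Mbar_{1,n}/\FF_p).
\]
So all differentials vanish over $\FF_p$, which is (3). Finally, (3) implies (1) by Proposition~\ref{prop:failure} and Lemma~\ref{lem:retract}.
\end{proof}

\section{Singular cohomology in genus one}\label{sec:singular}

We now work over $\CC$. Fix an odd prime $p$. Unless indicated otherwise, homology and cohomology have coefficients in $R=\ZZ_{(p)}$.

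\subsection{Reduction to a pencil}
The elliptic surface
\[
y^2=x^3-3v^4x+2w^6,\qquad[v:w]\in\PP^1,
\]
has discriminant $1728(v^{12}-w^{12})$. So it has twelve singular fibers, each with a single node. The monodromy group of such a fibration is $\mathrm{SL}_2(\ZZ)$~\cite[Part~II]{Moishezon}. The classifying map $\PP^1\to S$ is finite and flat of degree $24$, and it is \'etale over the cusp. Put
\[
K=\cK_d\times_S\PP^1.
\]
This is a compact complex manifold of dimension $d+1$. Its smooth fibers over $\PP^1$ are powers $E^d$ of elliptic curves, and near each singular fiber it is described by Proposition~\ref{prop:toric}.

\begin{theorem}\label{thm:K}
For every $d$, the cohomology $H^\ast(K)$ is torsion free.
\end{theorem}

This implies the first assertion of Theorem~\ref{thmC}. Indeed, by Lemma~\ref{lem:blowups}, the blowup formula, and induction on the number of markings, every $\Mbar_{1,A}\times_S\PP^1$ then has torsion free cohomology. For $p\geq5$, pullback along $\Mbar_{1,n}\times_S\PP^1\to\Mbar_{1,n}$ is injective, since its composite with the trace is multiplication by $24$.

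Inversion on the elliptic surface induces an involution $\iota$ of $K$ over $\PP^1$. Since $p$ is odd, every group on which it acts splits into eigenspaces. We call a class of degree $m$ \textbf{standard} if $\iota$ acts on it by $(-1)^m$. All classes on a smooth fiber are standard.

\subsection{The singular fibers}
Let $Y$ be a singular fiber of $K$. It is the quotient of $\{q=0\}\subset Z_d$ by $\ZZ^d$, and it is a union of torus orbits. The compact torus $T=(S^1)^d$ acts near $Y$ by rotating the coordinates $z_i$. Let $Y_+\subset Y$ be the nonnegative real locus, which we identify with $Y/T$. It is the real torus $\RR^d/\ZZ^d$, with the cell structure dual to the triangulation. An orbit of dimension $a$ lies over an open cell of dimension $a$. We compute with the sheaves on $Y_+$ familiar from tropical homology~\cite{IKMZ}.

\begin{proposition}\label{prop:fiber}
The standard part of $H^\ast(Y)$ is torsion free.
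\end{proposition}

\begin{proof}
The character lattice of the torus of $Z_d$, tensored with $R$, defines a local system $\mathscr L$ of rank $d+1$ on $Y_+$. Let $\mathscr F^b\subset\bigwedge^b\mathscr L$ be the subsheaf whose stalk on the cell dual to a cone $\tau$ is $\bigwedge^b\tau^\perp$. Filtering $Y$ by the dimension of orbits gives a spectral sequence
\[
E_1^{a,b}=\bigoplus_{\dim O_\tau=a}H_c^{a+b}(O_\tau)=\bigoplus_{\dim O_\tau=a}\textstyle\bigwedge^b\tau^\perp\Longrightarrow H^{a+b}(Y).
\]
Its rows are cellular cochain complexes, so $E_2^{a,b}=H^a(Y_+,\mathscr F^b)$. Since $\tau^\perp$ has rank $a$, we have $E_1^{a,b}=0$ for $a<b$. In particular $E_2^{b,b}$ is a submodule of $E_1^{b,b}$, and it is torsion free.

\smallskip
\noindent\textit{Comparison with the local system.}
We claim that $E_2^{a,b}=H^a(Y_+,\bigwedge^b\mathscr L)$ for $a>b$. Filter $\bigwedge^b\mathscr L$ by the subsheaves with stalks $\bigwedge^k\mathscr L\wedge\bigwedge^{b-k}\tau^\perp$. The piece with $k=0$ is $\mathscr F^b$. Every cone is unimodular. Contraction with $k$-tuples of ray generators therefore identifies the $k$-th graded piece with a sum, over the $k$-dimensional cones modulo $\ZZ^d$, of the pushforwards of the sheaves $\mathscr F^{b-k}$ of the corresponding orbit closures.

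On a smooth projective toric variety, $\mathscr F^i$ has cohomology only in degree $i$. To see this, filter by the Bia{\l}ynicki-Birula cells of a general one-parameter subgroup. Each cell is a union of orbits forming an affine space $\mathbf A^r$. The $E_1$ page of $\mathbf A^r$ is the $r$-th tensor power of that of $\mathbf A^1$, whose cohomology is $R$ in bidegree $(1,1)$.

Hence $\bigwedge^b\mathscr L/\mathscr F^b$ has cohomology only in degrees less than $b$, and the claim follows.

\smallskip
\noindent\textit{The action of the involution.}
The character $q$ spans a constant subsystem of $\mathscr L$ on which $\iota=1$. The quotient is the constant system $R^d$, on which $\iota=-1$. We obtain exact sequences
\[
H^a(Y_+)\otimes\textstyle\bigwedge^{b-1}R^d\to H^a(Y_+,\bigwedge^b\mathscr L)\to H^a(Y_+)\otimes\bigwedge^bR^d.
\]
The involution acts by $(-1)^{a+b-1}$ on the left and by $(-1)^{a+b}$ on the right. So the standard part of the middle term injects into a free module. We conclude that the standard part of $E_2^{a,b}$ is torsion free for all $a$ and $b$.

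\smallskip
\noindent\textit{The higher differentials.}
The toric endomorphism $(z,q)\mapsto(z^2,q^2)$ commutes with $\ZZ^d$, so it acts on $Y$. It preserves each orbit and acts on $E_1^{a,b}$ by $2^b$. For $r\geq 2$ the differential $d_r$ changes $b$, so its image is torsion. By induction on $r$, no nonzero differential enters the standard part of $E_r$, and the standard part of $E_{r+1}$ is a submodule of that of $E_r$. So the standard part of $E_\infty$ is torsion free, and the same holds for the abutment.
\end{proof}

Let $A=E^d$ be the fiber near $Y$ where $q$ takes a small real value $\varepsilon>0$, so that $E=\CC^\ast/\varepsilon^\ZZ$. The group $H_1(E)$ has a basis $\mathsf a,\mathsf b$, where $\mathsf a$ is the unit circle and $\mathsf b$ is the image of the positive real axis. Then $H_\ast(A)$ has a basis of monomials in the classes $\mathsf a_i,\mathsf b_i$ of the $d$ factors.

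\begin{lemma}\label{lem:vanishing}
A monomial with more factors $\mathsf a_i$ than factors $\mathsf b_i$ maps to zero in $H_\ast(K)$.
\end{lemma}

\begin{proof}
Let $N_+$ be the nonnegative real locus of $Z_d/\ZZ^d$ over $0\leq q\leq\varepsilon$. It is a compact manifold with corners, on which $q$ is locally a product of coordinates, and it deformation retracts to $Y_+$. The monomial is represented by a cycle $T'\cdot\gamma$. Here $T'\subset T$ is a subtorus, $\gamma$ is a cycle in $N_+\cap A$, and $\dim T'>\dim\gamma$. In $N_+$, the cycle $\gamma$ is homologous to a cellular cycle $\gamma'$ of $Y_+$. So $T'\cdot\gamma$ is homologous in $K$ to $T'\cdot\gamma'$. The latter is supported on the union of the orbits of complex dimension at most $\dim\gamma$. That union has no homology in degree $\dim T'+\dim\gamma>2\dim\gamma$.
\end{proof}

\subsection{The smooth fibers}

\begin{proposition}\label{prop:image}
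The image $Q$ of $H_\ast(A)\to H_\ast(K)$ is torsion free.
\end{proposition}

\begin{proof}
The module $Q$ is finitely generated over $R$. So it suffices to show that every homomorphism $\varphi\colon Q\to\FF_p$ lifts to a homomorphism $Q\to R$.

View $\varphi$ as a functional on $H_\ast(A)$. It is invariant under the monodromy group $\mathrm{SL}_2(\ZZ)$. This group preserves the K\"unneth summands of $H_\ast(E^d)$. Each summand is a tensor power $H_1(E)^{\otimes k}$, with a basis of words in $\mathsf a$ and $\mathsf b$. By Lemma~\ref{lem:vanishing}, $\varphi$ vanishes on words in which $\mathsf a$ occurs more often than $\mathsf b$. By invariance under $(\mathsf a,\mathsf b)\mapsto(\mathsf b,-\mathsf a)$, it also vanishes when $\mathsf b$ occurs more often. So $\varphi$ is zero on the summand if $k$ is odd. If $k=2i$, it is a function on the subsets $I\subset\{1,\dots,2i\}$ of size $i$, which record the positions of $\mathsf a$.

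Apply the transvection $\mathsf b\mapsto\mathsf b+\mathsf a$ to a word in which $\mathsf a$ occupies a set $J$ of fewer than $i$ positions. Invariance gives
\[
\sum_{I\supset J}\varphi(I)=0\qquad\text{whenever }|J|<i.
\]
By James's kernel intersection theorem~\cite[Corollary~17.18]{James}, which holds over every field, these equations define the Specht module of the partition $(i,i)$. That module is spanned by polytabloids. In the present terms, a polytabloid is the product of the intersection form of $H_1(E)$ over the pairs of a perfect matching of $\{1,\dots,2i\}$.

Let $\Delta_{rs}\subset K$ be the divisor where the markings $x_r$ and $x_s$ coincide. On $A$, the divisor $\Delta_{0r}$ restricts to the class of a point in the $r$-th factor. For $r,s\geq1$, the divisor $\Delta_{rs}-\Delta_{0r}-\Delta_{0s}$ restricts, up to sign, to the intersection form between the $r$-th and $s$-th factors. Hence $\varphi$ is the reduction modulo $p$ of evaluation against an integral polynomial in the classes $\Delta_{rs}$. This evaluation is defined on all of $H_\ast(K)$, and it is the required lift.
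\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:K}]
Let $\alpha\in H^m(K)$ be a standard torsion class. By Proposition~\ref{prop:fiber}, it restricts to zero on every singular fiber. So it is the image of a standard class in $H^m_c(K^\circ)$, where $f\colon K^\circ\to\Sigma$ is the smooth part of the fibration. As $\Sigma$ is a noncompact connected surface, the Leray spectral sequence reduces to
\[
0\to H^2_c(\Sigma,R^{m-2}f_\ast R)\to H^m_c(K^\circ)\to H^1_c(\Sigma,R^{m-1}f_\ast R)\to0.
\]
The involution acts by $(-1)^m$ on the left and by $(-1)^{m-1}$ on the right. So the standard part is the left-hand term. This is the module of monodromy coinvariants of $H^{m-2}(A)$, embedded by the Gysin map. Under Poincar\'e duality, $\alpha$ therefore lies in $Q$. By Proposition~\ref{prop:image}, $\alpha=0$.

The linking pairing between the torsion in $H^m(K)$ and the torsion in $H^{2d+3-m}(K)$ is perfect and $\iota$-invariant. The two degrees have opposite parity, so the pairing is perfect between the non-standard eigenspace in one and the standard eigenspace in the other. Hence the non-standard torsion vanishes as well.
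\end{proof}

\end{document}
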